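# Lattès maps are density points of robust maximal bifurcations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dujardin asked whether there are open sets of bifurcations near every Lattès map of a higher-dimensional projective space. We prove that there are, in every dimension $k\ge2$ and every degree $d\ge2$. More precisely, every Lattès map is a Lebesgue density point of the interior of the support of the bifurcation measure.

## 1. Introduction

Fix $k,d\ge2$. Let $\mathcal H$ be the space of holomorphic endomorphisms of $\mathbb P^k$ of algebraic degree $d$, and let $N=\dim\mathcal H-(k^2+2k)$ be the dimension of its moduli space. For $g\in\mathcal H$, let $\mu_g$ be the measure of maximal entropy and $\mathfrak L(g)$ the sum of its Lyapunov exponents. Put
$$\mathrm{Bif}=\operatorname{supp}dd^c\mathfrak L,\qquad \mathrm{Bif}_{\max}=\operatorname{supp}(dd^c\mathfrak L)^N\subset \mathrm{Bif}.$$
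The first set is the bifurcation locus [BBD]. The second is the preimage in $\mathcal H$ of the support of the bifurcation measure [BaB, GTV].

A map $L\in\mathcal H$ is a *Lattès map* if $L\circ\sigma=\sigma\circ D$, where $\sigma:V=\mathbb C^k\to\mathbb P^k$ is the quotient by a complex crystallographic group $\Gamma$, and $D$ is affine with linear part $\sqrt d$ times a unitary map.

### Previous results

Isolated Lattès maps are strict minima of $\mathfrak L$ in moduli space, and therefore bifurcate [BaB, BBD]. In dimension one, Buff and Gauthier [BG] proved that flexible Lattès maps also lie in the support of the bifurcation measure. In higher dimension, Berteloot and Bianchi [BeB] showed that $\mathrm{Bif}$ has Hausdorff dimension 2 in every parameter disc through a Lattès map that is accumulated in that disc by non-Lattès maps. They suggested that Lattès maps are foci of maximal bifurcations.

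Dujardin [Du] proved that $\mathrm{Bif}$ has nonempty interior; see also [Ta]. Gauthier, Taflin and Vigny [GTV] proved the same for $\mathrm{Bif}_{\max}$, by a specific construction developed further in [GT].

Dujardin [Du] asked whether there are open sets of bifurcations near every Lattès map. To my knowledge, the best previous answer is Biebler's [Bi]: if $k=2$ and $d$ exceeds a non-explicit bound depending on the underlying torus, then $L$ lies in the closure of the interior of $\mathrm{Bif}$.

### The new result

Let $\Omega$ be the interior of $\mathrm{Bif}_{\max}$. In an affine chart of the space of coefficients, write the maps near $L$ as $L+\xi$, with $\xi\in T=T_L\mathcal H$.

**Theorem.** *Let $k,d\ge2$ and let $L\in\mathcal H$ be any Lattès map. There is a finite union $\mathcal E$ of proper linear subspaces of $T$ such that, for every $\xi\notin\mathcal E$, the set $\{t\in\mathbb C:L+t\xi\in\Omega\}$ has Lebesgue density one at $t=0$. Consequently $L$ is a Lebesgue density point of $\Omega$.*

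This answers Dujardin's question for all Lattès maps, isolated or flexible. Compared with [Bi], it removes the restrictions on $k$ and $d$, replaces $\mathrm{Bif}$ by $\mathrm{Bif}_{\max}$, and replaces accumulation by density one. We do not claim that $L$ itself belongs to $\Omega$.

### Method

The starting point is the idea of [BG], credited there to Milnor. One rescales the perturbation parameter by the expansion at the postcritical set and computes the limit in flat coordinates. Here one such rescaling detaches a flat piece of the postcritical hypersurface, and a second one bends it (§§3–4).

The same rescaling shows that the direction of a disc can be steered under iteration. This gives a blender in the spirit of [BoD, Du] (§6). The idea of correcting a drifting direction is Biebler's. He builds the corrections by interpolation in high degree, whereas we find them in every generic perturbation. Finally, a rigidity argument gives $N$ independent critical relations (§§7–8).

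Throughout, $c$ and $C$ are positive constants that may change from line to line.

## 2. Flat coordinates

Let $\Lambda\subset\Gamma$ be the lattice of translations and $G$ the finite unitary group of linear parts. Let $A$ be the linear part of $D$, and put $\lambda=\sqrt d$.

Since $V/\Gamma$ is smooth, point stabilizers are generated by complex reflections (Chevalley–Shephard–Todd). The fixed hyperplanes of these reflections are the *mirrors*. They form a locally finite family, finite modulo $\Lambda$. Let $H$ be their union, and put
$$B=\sigma(H),\qquad \delta(z)=\operatorname{dist}(z,H).$$
For an affine hyperplane $P$, let $m(P)$ be the order of its pointwise stabilizer. The Jacobian divisor of $\sigma$ is $\sum_M(m(M)-1)M$. The Riemann–Hurwitz formula for $V/\Lambda\to\mathbb P^k$ gives $\sum(1-1/m_i)\deg B_i=k+1$, summed over the components of $B$. Hence
$$\deg B\le 2k+2,\ \text{ with equality only if every mirror has order }2.\tag{1}$$

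The group $\Gamma$ is generated by reflections, because the quotient of $V$ by the subgroup they generate is an unramified cover of $\mathbb P^k$. The group $G$ is irreducible, because its invariant Hermitian forms embed in $H^2(V/\Lambda,\mathbb R)^G=H^2(\mathbb P^k,\mathbb R)=\mathbb R$. It follows that the normals to the mirrors span $V$. It also follows that, for each mirror, some other mirror is neither parallel nor orthogonal to it.

We have $D\Gamma D^{-1}\subset\Gamma$. Thus $D$ sends mirrors to mirrors, $A$ permutes their directions, $m(P)$ divides $m(DP)$, and
$$\delta(Dz)\le\lambda\,\delta(z).\tag{2}$$
If $DP$ is a mirror, the ramification index of $L$ along $\sigma(P)$ is $m(DP)/m(P)$.

As $A$ normalizes $G$, Schur's lemma gives $r\ge1$ with $A^r=a\,\mathrm{Id}$ and $|a|\ge4$. Put $F=D^r$.

For $\xi\in T$, put $f_t=L+t\xi$ and $\xi_n=\partial_tf_t^n|_{t=0}$. We identify $\xi$ with the section $\xi_1$ of $L^*T\mathbb P^k$. Its values at two distinct points, or its 1-jet at one point, can be prescribed arbitrarily. The chain rule reads
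$$\xi_{n+i}=\xi_i\circ L^n+(L^i)_*\xi_n.\tag{3}$$

## 3. The rescaling limit

Let $P$ be a hyperplane such that $D^iP$ is a mirror for large $i$. Then $m(D^iP)$ equals a constant $m\ge2$ for $i\ge i_0$. We call $P$ *critical* if $m(P)<m(DP)=m$.

Choose unitary coordinates $z=(x,y)\in\mathbb C\times\mathbb C^{k-1}$ with $P$ parallel to $\{x=0\}$. For $p\in P$, define the isometries $I_i(z)=D^i(p+\lambda^{-i}z)$. For $i\ge i_0$ there are holomorphic maps $\Psi_i:\mathbb C^k\to\mathbb P^k$ such that
$$\sigma I_i(x,y)=\Psi_i(x^m,y),\qquad L\Psi_i=\Psi_{i+1}A_m,\qquad A_m(u,y):=(\lambda^mu,\lambda y).$$

Let $\delta_i(p)$ be the minimum of $1$ and the distance from $D^ip$ to the mirrors not parallel to $D^iP$. The maps $\Psi_i$ lie in a compact family, and $|\operatorname{Jac}\Psi_i(0)|\ge c\delta_i^C$. So $\Psi_i$ has a local inverse on a ball of radius $c\delta_i^C$, with $C^2$ norm at most $C\delta_i^{-C}$. Consequently, for $|w|,|t|\le c\delta_{i+1}^C$,
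$$\Psi_{i+1}^{-1}f_t\Psi_i(w)=A_mw+t\xi^{(i)}+O\big(\delta_{i+1}^{-C}|t|(|w|+|t|)\big),\qquad |\xi^{(i)}|\le C\delta_{i+1}^{-C}.\tag{4}$$

Call $p$ *$\kappa$-tempered* if $\delta_i(p)\ge\kappa/(i+1)$ for all $i\ge0$. Call it *$(\kappa,n)$-good* if, in addition, $\delta_i(p)\ge\kappa/(n-i+1)$ for $0\le i\le n$.

A complex line in $P$ is *transverse* if it is transverse to all mirrors not parallel to $P$. In a bounded part of such a line, $\{\delta_i<\rho\}$ is covered by $O(\lambda^{2i})$ discs of radius $O(\rho\lambda^{-i})$. Summing over $i$, we find that in this bounded part
$$\operatorname{area}\{p\text{ is not }(\kappa,n)\text{-good}\}\le C\kappa^2\quad\text{for every }n.\tag{5}$$
In particular, almost every point of $P$ is tempered.

Let $b_i$ be the vector $\xi_i(\sigma p)$ read in the chart $\Psi_i$. By (3), $b_{i+1}=A_mb_i+\xi^{(i)}$. Therefore, uniformly over $\kappa$-tempered points,
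$$b_i=\big(\lambda^{mi}(\tau(p)+o(1)),\ O(\lambda^i)\big).$$
This defines the *displacement* $\tau(p)=\tau_\xi(p)$. It is linear in $\xi$ and bounded on $\kappa$-tempered points.

**Lemma 1.** *Given $\kappa$, for all small $\rho>0$ the following holds as $n\to\infty$, uniformly for $(\kappa,n)$-good $p$ and $|s|,|z|<\rho$:*
$$f^n_{s\lambda^{-mn}}\,\sigma(p+\lambda^{-n}z)=\Psi_n\big((x^m+s\tau(p),\,y)+o(1)\big).$$
*The argument of $\Psi_n$ stays in a ball on which $\Psi_n$ is a chart with uniform bounds.*

*Proof.* Put $t=s\lambda^{-mn}$ and $q_i=(\lambda^{m(i-n)}x^m,\lambda^{i-n}y)+tb_i$. Then $q_{i+1}=A_mq_i+t\xi^{(i)}$, and $|q_i|\le C_1\rho\lambda^{i-n}$ for $i\le n$.

Let $w_i$ be the true orbit, read in the chart $\Psi_i$. We have $w_{i_0}-q_{i_0}=O(|t|\lambda^{-n})$. As long as $|w_i|\le2C_1\rho\lambda^{i-n}$, formula (4) applies if $\rho$ is small, because $\delta_{i+1}\ge\kappa/(n-i)$. Its error term is $O(n^C|t|\lambda^{i-n})$. Since $m\ge2$,
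$$|w_i-q_i|\le Cn^C|t|\sum_{j\le i}\lambda^{m(i-j)}\lambda^{j-n}=O\big(n^C\lambda^{-n}\lambda^{m(i-n)}\big).$$
For large $n$ this preserves the bound on $w_i$ up to $i=n$, and proves the lemma. ∎

Call $\Sigma\subset P$ *thick* if it is a compact subset of positive area of a transverse line, its points are $\kappa$-tempered for some $\kappa$, and $\inf_\Sigma|\tau|>0$. By Fubini's theorem, $P$ contains a thick set unless $\tau=0$ almost everywhere.

If $P$ is critical, then at tempered points the image of $(L^i)_*$ is tangent to $B$ for all $i\ge1$. By (3), the displacement at $D^{-j}\gamma p$, for $\gamma\in\Gamma$, is then a fixed nonzero multiple of $\tau(p)$. Hence:

> **(6)** If $\Sigma$ is thick in a critical hyperplane, or in an iterated preimage of one, then every set $D^{-j}\gamma\Sigma$ is thick.

For a critical $P$, put $q=m/m(P)\ge2$ and use $(w,y)=(x^{m(P)},y)$ as a chart at $\sigma(p)$. In this chart and $\Psi_1$, we have $L(w,y)=(\lambda^mw^q,\lambda y)$. Let $\xi^u$ be the first component of $\xi$. The function $\partial_w\xi^u|_{w=0}$ is holomorphic on $P\cap\{\delta_1>0\}$.

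**Lemma 2.** *There is a finite union $\mathcal E$ of proper subspaces of $T$ such that, for $\xi\notin\mathcal E$:*

*(a) every mirror is parallel to a hyperplane $D^{-j}P$ that contains a thick set, with $P$ critical and $j\ge0$;*

*(b) some critical hyperplane contains a thick set on which $\partial_w\xi^u\neq0$.*

*Proof.* Fix a mirror $M$, and a forward image $M'$ of $M$ after which the order is constant. The hyperplanes $D^{-i}(M'+\omega)$, with $\omega\in\Lambda$, become dense, so some of them are not mirrors. Following one forward, we find a critical hyperplane $P$. Put $C_1=\sigma(P)$, $B_1=L(C_1)$ and $B_2=L(B_1)$.

We claim that, for some $\xi$, the function $\tau_\xi$ is not almost everywhere zero on some critical hyperplane $P'$ with $L\sigma(P')=B_1$. Suppose otherwise. Then, for almost every $y\in B_1$, every critical point $o\in L^{-1}(y)$ and every $\xi$,
$$\sum_{i\ge0}(L^i)_*^{-1}\,\xi(L^io)=0\quad\text{in }T_y\mathbb P^k/T_yB.\tag{7}$$
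Here $(L^i)_*$ is the isomorphism between the normal lines to $B$ at $y$ and at $L^iy$.

If two critical points $o\ne o'$ lay over $y$, subtracting would give $\xi(o)-\xi(o')\in T_yB$ for all $\xi$, which is false. So $C_1$ is the only critical component over $B_1$, and $L:C_1\to B_1$ is birational.

Suppose next that two generic points $y\ne y'$ of $B_1$ have the same image. Apply (7) to $\xi=Z\circ L$, where $Z$ is a holomorphic vector field on $\mathbb P^k$. We get $L_*Z(y)=L_*Z(y')$ in the normal line at $Ly$. This fails when $Z$ vanishes at $y'$ and is transverse to $B$ at $y$. So $L:B_1\to B_2$ is birational too.

It follows that $\deg B_1=d^{k-1}\deg C_1$ and $\deg B_2=d^{2k-2}\deg C_1$. In particular $B_1\ne B_2$. By (1), we must have $k=d=2$, the degrees of $C_1,B_1,B_2$ are $1,2,4$, all mirrors have order $2$, and $B=B_1\cup B_2$. Then $L^*B_1-2C_1$ is a reduced curve of degree $2$ contained in $B$, so it equals $B_1$. This gives $B_2=B_1$, a contradiction. The claim is proved.

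Thus the $\xi$ with $\tau_\xi=0$ almost everywhere on $P'$ form a proper subspace. Since $A$ normalizes $G$ and $A^r$ is scalar, some $D^{-j}\gamma P'$ is parallel to $M$. There are finitely many mirror directions, so (6) gives (a). For (b), also exclude the proper subspace of those $\xi$ for which $\partial_w\xi^u\equiv0$ on $P'$. ∎

From now on we fix $\xi\notin\mathcal E$.

## 4. A curved piece of the postcritical set

**Proposition 3.** *Let $E\subset\mathbb C$ be measurable, with positive upper density at $0$. There exist nonzero $t_j\in E$ tending to $0$, integers $n_j$, a constant $C_0\ge2$, a ball $O\Subset V\setminus H$, and holomorphic functions $R_j$ on $\mathcal B_j\times O$, where $\mathcal B_j=\{g:|g-f_{t_j}|<|t_j|^{C_0}\}$, with the following properties.*

*(i) The hypersurface $W_{j,g}=\{R_j(g,\cdot)=0\}$ satisfies $\sigma(W_{j,g})\subset g^{n_j}(\operatorname{Crit}g)$.*

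*(ii) $R_j(g,z)$ converges uniformly to a submersion $R(z)$.*

*(iii) The tangent hyperplanes of $W=\{R=0\}$ are $\ker(\ell_1-\alpha\ell_2)$, where $\ell_1,\ell_2$ are independent linear forms and $\alpha$ fills a nonempty open subset of $\mathbb C$.*

*Proof.* **A sheet of the critical set.** Take $P$ and a thick set $\Sigma$ from Lemma 2(b), with $\Sigma$ of small diameter. For $\xi'$ near $\xi$, the Jacobian of $g=L+t\xi'$ near $\sigma(\Sigma)$ is
$$\lambda^{k-1}\big(q\lambda^mw^{q-1}+t\,\partial_w\xi'^u(0,y)\big)+O(|tw|+|t|^2).$$
Substitute $w=t^{1/(q-1)}\tilde w$, divide by $t$, and apply the implicit function theorem. We obtain a graph $y\mapsto o_g(y)\in\operatorname{Crit}g$, holomorphic in $(t^{1/(q-1)},\xi',y)$. On it $|w|=O(|t|^{1/(q-1)})$, so $|x|=o(|t|^{1/m})$.

**First rescaling.** By (5), for some $\kappa$ there are $(\kappa,n)$-good points $p_n\in\Sigma$ for all $n$. Take $\rho$ from Lemma 1. By the hypothesis on $E$, there is a disc $\mathcal S\Subset\{0<|s|<\rho\}$ such that, along a subsequence, the sets
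$$E_n=\{s\in\mathcal S:s\lambda^{-mn}\in E\}$$
have area bounded below. Passing to a further subsequence, we may assume that $\mathbf 1_{E_n}$ converges weakly to a nonzero function $\varrho\ge0$, that $\tau(p_n)\to\tau_1\ne0$, and that the isometries $I_n$ attached to $p_n$ converge to $I$ modulo $\Lambda$.

For $t=s\lambda^{-mn}$, Lemma 1 gives
$$f_t^n\,o_{f_t}\big(y(p_n)+\lambda^{-n}y\big)=\sigma\Phi_n(s,y),\qquad \Phi_n(s,y)\to\Phi(s,y)=I\big((s\tau_1)^{1/m},y\big),$$
with $\Phi_n$ holomorphic. The map $\Phi$ is a biholomorphism from $\mathcal S\times\{|y|<\rho/2\}$ onto an open set $\mathcal O\subset V$. Let $\mathsf s_n$ and $\mathsf s$ be the first coordinates of $\Phi_n^{-1}$ and $\Phi^{-1}$. Then $\mathsf s_n\to\mathsf s$ on compact subsets of $\mathcal O$. The level sets of $\mathsf s$ are parallel to a mirror $M_1$.

**Choosing the parameter.** By Lemma 2(a), there is a thick set $\Sigma_2$ in a hyperplane neither parallel nor orthogonal to $M_1$. Choose $z_0\in\mathcal O$ such that $\mathsf s(z_0)$ is a density point of $\{\varrho>0\}$.

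By (6), there are thick sets $F^{-i}(\Sigma_2+\omega_i)$, with $\omega_i\in\Lambda$, within $O(|a|^{-i})$ of $z_0$. Their images under $\mathsf s$ have area at least $c|a|^{-2i}$. So one of them, say $\Sigma'\subset\mathcal O$, satisfies $\int_{\mathsf s(\Sigma')}\varrho>0$.

Since $\mathsf s_n\to\mathsf s$ in $C^1$, the sets $\mathsf s_n(\Sigma')$ converge in measure to $\mathsf s(\Sigma')$. Hence $\Sigma'\cap\mathsf s_n^{-1}(E_n)$ has area bounded below for large $n$. By (5), for some $\kappa'$ it contains $(\kappa',n')$-good points for every $n'$.

We use primes for the data attached to $\Sigma'$. Choose $n'=n'(n)$ so that $c\le|t|\lambda^{m'n'}\le\rho'/2$ for all $t\in\lambda^{-mn}\mathcal S$. Then choose a $(\kappa',n')$-good point
$$p'_n=\Phi_n(s_n,y_n)\in\Sigma'\quad\text{with }s_n\in E_n,$$
and put $t_n=s_n\lambda^{-mn}\in E$. We may assume that $t_n\lambda^{m'n'}\tau(p_n')\to u_0\ne0$ and that $I'_{n'}\to I'$ modulo $\Lambda$.

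**Second rescaling.** We have
$$\Phi_n(s_n,y_n+\lambda^{-n'}y)=p_n'+\lambda^{-n'}(Jy+o(1)),$$
where $J$ is an isomorphism from $\mathbb C^{k-1}$ onto the direction of $M_1$. By Lemma 1, $f_{t_n}^{n+n'}$ sends the corresponding critical points to
$$\Psi'_{n'}\big((x'(Jy)^{m'}+u_0,\ y'(Jy))+o(1)\big).$$
On the direction of $M_1$, the map $y'$ is a system of coordinates, because the two hyperplanes are not orthogonal. There $x'=\ell(y')$ with $\ell\ne0$, because they are not parallel. So, for small $y$, these postcritical pieces lift to pieces of hypersurface in $V\setminus H$ that converge to the image under $I'$ of
$$x'=\big(\ell(y')^{m'}+u_0\big)^{1/m'}.$$
As $m'\ge2$ and $u_0\neq0$, the right side is a non-affine function of $\ell(y')$. This gives (iii).

Finally, $n+n'=O(\log(1/|t_n|))$. So the Lipschitz constant of $g\mapsto g^{n+n'}o_g(y)$ near $f_{t_n}$ is at most $|t_n|^{-C}$. For large $C_0$, we therefore get the same limit uniformly for $|g-f_{t_n}|<|t_n|^{C_0}$. Writing the lifted pieces as graphs over $y'$ defines the functions $R_j$. ∎

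We fix the data of Proposition 3. The rest of the paper proves that $f_{t_j}\in\Omega$ for large $j$.

## 5. A good direction, and orbits avoiding the mirrors

We choose a unit vector $v$ tangent to $W$ at a point $z_*$ so that, with $\ell_*=\partial_zR(z_*)$:

- **(V1)** $v$ is parallel to no mirror.
- **(V2)** For some $C$, the real segment $[0,\varepsilon^{-C}]v$ is $\varepsilon$-dense in $V/\Lambda$ for all small $\varepsilon$.
- **(V3)** $\ell_*(\beta v)\ne0$ for every nonzero antilinear map $\beta:V\to V$ commuting with $G$.

This is possible. By (iii), the vectors tangent to $W$ cover an open set, and we check that almost all of them work. This is clear for (V1).

By Borel–Cantelli, almost every $v$ satisfies $|\chi(v)|\ge c\|\chi\|^{-2k}$ for all nonzero $\chi$ in the dual lattice. Take a bump function of radius $\varepsilon$ and mean one on the torus. By its Fourier expansion, its average over any translate of $[0,l]v$ is $1+O(\varepsilon^{-C}/l)$. This gives (V2).

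By Schur's lemma, a nonzero $\beta$ as in (V3), if one exists, is invertible and unique up to a scalar. Condition (V3) then reads $\ell_1(\beta v)\ell_2(v)\ne\ell_2(\beta v)\ell_1(v)$. The difference of the two sides comes from a nonzero sesquilinear form, so (V3) holds for almost every $v$.

Choose $\theta_0\in(0,1)$ so that no vector within $\theta_0$ of $v$ is parallel to a mirror. A holomorphic map $\varphi$ from a disc, or from $\mathbb C$, to $V$ is *admissible* if $|\varphi'-v|\le\theta_0$. Its *rescalings* $w\mapsto F^n\varphi(a^{-n}w)$ are then admissible.

Admissible curves are uniformly transverse to the mirrors. So there is an integer $Q$ such that, in any unit disc and for $\varepsilon\le1$, the set $\{\delta\circ\varphi<\varepsilon\}$ is covered by $Q$ sets of diameter at most $Q\varepsilon$. We may therefore fix $\rho_0\in(0,1/4)$ such that:

> **(8)** Every unit disc in the domain of an admissible curve $\varphi$ contains a point where $\delta\circ\varphi\ge4\rho_0$.

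Put $K_\varepsilon=\{z:\delta(F^nz)\ge\varepsilon\text{ for all }n\ge0\}$ and $K=\bigcup_{\varepsilon>0}K_\varepsilon$. By (2), $D^{-1}K=K$.

**Lemma 4.** *For every $\rho>0$ there is $\varepsilon>0$ such that, for every admissible $\varphi$, the components of $\varphi^{-1}(V\setminus K_\varepsilon)$ have diameter at most $\rho$.*

*Proof.* We may assume $(2Q+1)\rho<1$. Choose $p$ with $|a|^{-p}\le\rho$, then $\varepsilon$ with $Q|a|^p\varepsilon\le\rho$. Let $\mathcal U_n(\varphi)$ be the open set where $\delta(F^i\varphi)<\varepsilon$ for some $i<np$. By compactness of paths, it suffices to show that every path in $\mathcal U_n(\varphi)$ has diameter at most $\rho$. We use induction on $n$, the case $n=0$ being empty.

Let $\tilde\varphi$ be the $p$-th rescaling of $\varphi$. By (2),
$$a^p\,\mathcal U_{n+1}(\varphi)\subset\{\delta\circ\tilde\varphi<|a|^p\varepsilon\}\cup\mathcal U_n(\tilde\varphi).$$
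Suppose that a path in this union joins the centre of a unit disc to its boundary. In that disc, the distances to the centre of the points of the first set are covered by $Q$ intervals of length $\rho$. So the path crosses an annulus of width greater than $\rho$ while staying in $\mathcal U_n(\tilde\varphi)$. This contradicts the induction hypothesis. Hence paths in $\mathcal U_{n+1}(\varphi)$ have diameter at most $|a|^{-p}\le\rho$. ∎

In particular $\varphi^{-1}(K)$ is dense in the domain of $\varphi$, and $K$ is dense in $V$.

## 6. Steering and the blender

Define $\Lambda$-periodic meromorphic vector fields on $V$ by
$$X_n(z)=\sigma'(F^nz)^{-1}\xi_{rn}(\sigma z),\qquad S_n=a^{-n}\partial_vX_n.$$
They are holomorphic where $F^nz\notin H$. By (3),
$$X_{n+i}=a^iX_n+X_i\circ F^n,\qquad S_{n+i}=S_n+S_i\circ F^n.\tag{9}$$
The vector $S_n$ measures, to first order in $t$, how $f_t^{rn}$ turns the direction $v$. Write $\Delta(z,\rho)=\{z+wv:|w|\le\rho\}$.

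**Lemma 5.** *For every $z_0\in V$ and every nonzero linear form $\nu$, there are $n\ge1$ and $z\in\Delta(z_0,\rho_0/4)$ such that*
$$\delta(F^nz)\ge4\rho_0\qquad\text{and}\qquad\operatorname{Re}\nu(S_n)>1\ \text{ on }\Delta(z,2\rho_0|a|^{-n}).$$

*Proof.* **Step 1: exponentially large values.** By Lemma 2(a) and (6), there is a thick set $\Sigma$, disjoint from $H$, in a hyperplane whose unit normal $\mathbf n$ satisfies $\nu(\mathbf n)\ne0$. By (5), choose $(\kappa,rn)$-good points $p_n\in\Sigma$.

Let $z$ range over a fixed ball relatively compact in $\{|z|<\rho,\ x\neq0\}$. Lift the formula of Lemma 1 to $V$. Differentiate it in $s$ at $s=0$, and then in $z$ along $v$. By Cauchy's estimates,
$$|a|^{-mn}S_n(p_n+|a|^{-n}z)=\tfrac{1-m}{m}\,\tau(p_n)\,x^{-m}\,x(v)\,\mathbf n+o(1).$$
By (V1), $x(v)\ne0$. So $|\nu(S_n)|\ge c|a|^{2n}$ on a ball of radius $c|a|^{-n}$. Both $\delta$ and $\delta\circ F^n$ are bounded below on this ball, uniformly for large $n$.

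By (V2), for a large fixed integer $l$, the disc $F^{ln}\Delta(z_0,\rho_0/8)$ meets this ball modulo $\Lambda$. By (9), at the corresponding point of $\Delta(z_0,\rho_0/8)$, one of $|\nu(S_{ln})|$ and $|\nu(S_{ln+n})|$ is at least $c|a|^{2n}/2$. Thus there are $c_1>0$, arbitrarily large integers $i$, and points $z_i\in\Delta(z_0,\rho_0/8)$ with
$$\delta(F^iz_i)\ge c_1,\qquad|\nu(S_i(z_i))|\ge e^{2c_1i}.\tag{10}$$

**Step 2: choosing the sign.** For such an $i$ and $0\le n\le i$, put
$$h_n(w)=\nu\big(S_n(z_i+a^{-n}wv)\big).$$
This function has poles only where $F^nz_i+wv\in H$. Their number in $|w|\le2$, counted with multiplicity, is uniformly bounded, since they come from zeros of $\operatorname{Jac}\sigma$.

Choose $r_n\in[1,2]$ so that $\delta(F^nz_i+wv)\ge c$ on $|w|=r_n$. Put $M_n=\max(1,\max_{|w|=r_n}|h_n|)$. Let $\Pi_n$ be the Blaschke product of the disc $|w|<r_n$ whose zeros are the poles of $h_n$ in that disc. Then $|\Pi_nh_n|\le M_n$. So $|h_n|\le C_\varepsilon M_n$ at the points of this disc where $\delta(F^nz_i+wv)\ge\varepsilon$.

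By (10), $M_i\ge ce^{2c_1i}$, while $M_0=1$. By (9),
$$h_{n+1}(w)=h_n(w/a)+O(1)\quad\text{on }|w|=r_{n+1}.\tag{11}$$
By (2), $\delta(F^nz_i+wv/a)$ is bounded below for these $w$. Hence $M_{n+1}\le CM_n$.

Let $n=n(i)<i$ be the last index with $M_{n+1}\ge e^{c_1}M_n$. It exists for large $i$, and $M_{n+1}\ge e^{-c_1i}M_i$. Hence $M_n\to\infty$ and $n\to\infty$ as $i\to\infty$.

Pass to a subsequence along which $r_n$, $\Pi_n$, $\Pi_nh_n/M_n$ and $F^nz_i$ modulo $\Lambda$ all converge. Off a finite set, $h_n/M_n$ converges to a meromorphic function $h$, and $\limsup|h|\le1$ at the boundary of its disc. By (11), $|h|\ge e^{c_1}$ at some point of $|w|\le1/2$. By the maximum principle, $h$ has a pole. Hence there is a fixed closed disc $\Delta_1$ on which $\operatorname{Re}h_n\ge M_n$ for large $i$.

Fix $p$ such that $a^p\Delta_1$ has radius at least $2$. By (8), there is $z$ with $\delta(F^{n+p}z)\ge4\rho_0$ and
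$$\Delta(z,2\rho_0|a|^{-n-p})\subset z_i+a^{-n}\Delta_1v.$$
On this disc $\delta\circ F^{n+p}\ge2\rho_0$, so $S_p\circ F^n$ is bounded independently of $i$. Thus $\operatorname{Re}\nu(S_{n+p})\ge M_n-C>1$ there for large $i$. Finally, $z\in\Delta(z_0,\rho_0/4)$ because $n\to\infty$. ∎

Given $\varepsilon>0$ and $g$ close enough to $L$, the map $g^r$ lifts on $\{\delta\circ F>\varepsilon/4\}$ to a holomorphic map $F_g$ uniformly close to $F$. Call $z$ *$\varepsilon$-safe for $g$* if its forward $F_g$-orbit is defined and stays in $\{\delta\ge\varepsilon\}$.

Let $\mathcal D_\theta$ be the family of holomorphic discs
$$w\mapsto z_0+wv+\psi(w),\qquad|w|\le\rho_0,$$
where $z_0\in V$ is arbitrary, $\psi$ takes values in $v^\perp$, $\psi(0)=0$, $|\psi'|\le\theta$ and $|\psi''|\le\theta^2$.

**Proposition 6.** *There are $\theta\in(0,\theta_0)$ and $\varepsilon_0>0$ such that, for all small $t\ne0$ and all $g$ with $|g-f_t|\le|t|^2$, every disc of $\mathcal D_\theta$ contains an $\varepsilon_0$-safe point for $g$.*

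*Proof.* Apply Lemma 5 to $\nu=-\langle\cdot,\mathbf e\rangle$, where $\mathbf e$ is a unit vector of $v^\perp$. With $\delta(F^nz)>3\rho_0$ in place of $\delta(F^nz)\ge4\rho_0$, its conclusion is an open condition on $(z_0,\mathbf e)$. By compactness modulo $\Lambda$, we can always take $n\le n_1$ for a fixed $n_1$.

On the ball of radius $2\rho_0|a|^{-n}$ about $z$, (2) gives $\delta\circ F^i\ge2\varepsilon_0:=\rho_0|a|^{-n_1}$ for $i\le n$. On this ball $F_g^n=F^n+tX_n+O(|t|^2)$. All implied constants below are independent of $\theta$ and $t$.

Take a disc of $\mathcal D_\theta$ centred at $z_0$. Put $\mathbf e=\bar t\psi'(0)/|t\psi'(0)|$, or choose $\mathbf e$ arbitrarily if $\psi'(0)=0$. Take the corresponding $n$ and $z$. For small $\theta$, the part of the disc lying over $\Delta(z,\frac32\rho_0|a|^{-n})$ is well inside the above ball. For small $t$, its image under $F_g^n$ contains a graph $\tilde\psi$ of radius $\rho_0$. At corresponding points,
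$$\tilde\psi'=\psi'+t\,\pi S_n(z_0+wv)+O(|t|\theta+|t|^2),\qquad|\tilde\psi''|\le\theta^2/2+O(|t|),$$
where $\pi$ is the orthogonal projection onto $v^\perp$.

Note that $|\psi'-\psi'(0)|\le\theta^2$. If $|\psi'(0)|\le\theta/2$, then $|\tilde\psi'|\le\theta/2+\theta^2+O(|t|)$. Otherwise,
$$\begin{aligned}|\tilde\psi'|^2&=|\psi'|^2+2|t||\psi'(0)|\operatorname{Re}\langle S_n,\mathbf e\rangle+O(|t|\theta^2+|t|^2)\\&\le\theta^2-|t|\theta+O(|t|\theta^2+|t|^2).\end{aligned}$$
Fix $\theta$ small, and then take $t$ small. In both cases the new graph belongs to $\mathcal D_\theta$, and the intermediate iterates stay in $\{\delta\ge\varepsilon_0\}$.

Repeating this step gives nested compact subsets of the original disc. Any point of their intersection is $\varepsilon_0$-safe. ∎

## 7. Infinitesimal rigidity

Let $\zeta\in T$, and define $X_n^\zeta$ as above with $\zeta$ in place of $\xi$. On $K$, put
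$$\eta=-\sum_{n\ge0}a^{-n-1}X_1^\zeta\circ F^n.$$
This vector field is bounded and continuous on each $K_\varepsilon$. It is the lift of $-\lim(L^n)_*^{-1}\zeta_n$, so it is $\Gamma$-equivariant. It satisfies
$$\eta\circ F^n=a^n\eta+X_n^\zeta\ \text{ on }K,\qquad \eta\circ L^n=(L^n)_*\eta+\zeta_n\ \text{ on }\sigma(K).\tag{12}$$

Let $\varphi$ be an admissible curve and $\ell(w)$ a holomorphic family of linear forms. Call $(\varphi,\ell)$ *extendable* if the function $\ell(w)\,\eta(\varphi(w))$ extends from $\varphi^{-1}(K)$ to a holomorphic function on $\varphi^{-1}(V\setminus H)$. The extension is unique, by density.

**Lemma 7.** *If some pair with $\varphi'(0)=v$ and $\ell(0)=\ell_*$ is extendable, then $\zeta$ is tangent to the conjugacy class of $L$.*

*Proof.* **Step 1: passing to all lines.** By (12), extendability is preserved by rescaling. It is also preserved by translations in $\Lambda$.

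We show that it passes to locally uniform limits $(\varphi_j,\ell_j)\to(\varphi,\ell)$, with convergence of the extensions. By Lemma 4 and the maximum principle, the extensions are locally uniformly bounded on $\varphi^{-1}(V\setminus H)$. Suppose $\varphi(w)\in K_\varepsilon$. For fixed $n$ and large $j$, we have $\delta(F^i\varphi_j)\ge\varepsilon/2$ for $i\le n$ on the disc of radius $\varepsilon|a|^{-n}/8$ about $w$. Lemma 4, applied to the $n$-th rescaling, gives a point of this disc that $\varphi_j$ maps into $K_{\varepsilon'}$, with $\varepsilon'$ depending only on $\varepsilon$. Since $\eta$ is continuous on $K_{\varepsilon'}$, every limit of the extensions takes the required value at $w$.

Rescaling the given pair at $0$ now shows that some line of direction $v$, with the constant form $\ell_*$, is extendable. By (V2), every line of direction $v$ is. The extensions define a continuous $\Lambda$-periodic function $U$ on $V\setminus H$. It is holomorphic along these lines and equals $\ell_*\eta$ on $K$.

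**Step 2: the form of $U$.** Periodic points of $F$ are dense in $V/\Lambda$. Take one outside $H$ as origin, of period $n$, and put $b=a^n$. By (12) and density,
$$U(bz)=bU(z)+Y(z)\quad\text{whenever }bz\notin H,$$
where $Y=\ell_*X_n^\zeta$ is holomorphic at such $z$.

Expand $Y=\sum Y_i$ into homogeneous terms at $0$. Near $0$, put $U_0=\sum_{i\ne1}Y_i/(b^i-b)$ and $\chi=U-U_0$. Then
$$\chi(bz)=b\chi(z)+Y_1(z).\tag{13}$$
The derivative $\partial_v\chi$ is continuous, by Cauchy's formula, and $\partial_v\chi(bz)=\partial_v\chi(z)+Y_1(v)/b$. Taking $z=0$ gives $Y_1(v)=0$, and then $\partial_v\chi$ is constant. Adding a linear form to $U_0$, we may assume $\partial_v\chi=0$.

Equation (13) extends $\chi$ to a continuous function on $V$, invariant under $\mathbb Cv$. The two functional equations and (2) show that $U-\chi$ is holomorphic on all of $V\setminus H$.

For $\omega\in\Lambda$, the continuous function $\chi(\cdot+\omega)-\chi$ is therefore holomorphic off $H$, hence entire. The vectors $\omega$ with this property form a closed group containing $\Lambda+\mathbb Cv$, so they fill $V$. Thus the distribution $\bar\partial\chi$ is invariant under all translations, hence constant. We conclude that $U$ is the sum of a holomorphic function on $V\setminus H$ and an antilinear form vanishing on $v$.

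**Step 3: symmetry.** Consider the linear forms $\ell$ such that $\ell\eta$ is the restriction to $K$ of a holomorphic function on $V\setminus H$ plus an antilinear form. They form a $G$-invariant subspace containing $\ell_*$, hence all of $V^*$. So $\eta=Z+\beta$ on $K$, with $Z$ holomorphic on $V\setminus H$ and $\beta$ antilinear.

This decomposition is unique because $K$ is dense. Hence $\beta$ commutes with $G$, and $\ell_*(\beta v)=0$ by Step 2. By (V3), $\beta=0$.

Thus $Z$ descends to a holomorphic vector field on $\mathbb P^k\setminus B$ satisfying $Z\circ L^n=(L^n)_*Z+\zeta_n$. Every point of $\mathbb P^k$ has an iterated preimage outside $B$, and $L^n$ is open. So $Z$ is locally bounded and extends to $\mathbb P^k$. Finally $\zeta=Z\circ L-L_*Z$ is tangent to the conjugacy class. ∎

## 8. Independent relations and the proof of the theorem

A holomorphic vector field with $Z\circ L=L_*Z$ vanishes at all repelling periodic points, hence identically. So the conjugacy class of $L$ has dimension $k^2+2k$. Fix a complement $T_0\subset T$ of its tangent space. Then $\dim T_0=N$.

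Fix $\varepsilon$, and let $(z_n)$ be the orbit of an $\varepsilon$-safe point $z$ for a map $g$ close to $L$. For all $g'$ in a neighbourhood of $L$ depending only on $\varepsilon$, the map $F_{g'}$ has inverse branches
$$B(z_{n+1},\varepsilon/2)\to B(z_n,\varepsilon/4)$$
that contract by a factor $1/2$. They define holomorphic continuations $z_n(g')$ of the orbit. The derivative of $z(g')=z_0(g')$ at $g$ in the direction $\zeta$ is
$$\eta_{g,\zeta}(z)=-\sum_{n\ge0}\big((F_g^{n+1})'(z)\big)^{-1}(\partial_\zeta F_g)(z_n).$$
It is bounded by $C_\varepsilon|\zeta|$. If $g_j\to L$, $\zeta_j\to\zeta$, and points $z^{(j)}$ that are $\varepsilon$-safe for $g_j$ converge to $z$, then $z\in K_\varepsilon$ and $\eta_{g_j,\zeta_j}(z^{(j)})\to\eta(z)$.

Let $\frac12\mathcal B_j$ be the ball concentric with $\mathcal B_j$ of half its radius.

**Proposition 8.** *There is $\varepsilon>0$ such that, for all large $j$ and all $g\in\frac12\mathcal B_j$, the following holds. As $z$ ranges over the $\varepsilon$-safe points of $W_{j,g}$, the differentials at $g$ of the functions $g'\mapsto R_j(g',z(g'))$ span $T_0^*$.*

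*Proof.* Suppose not. Along a subsequence, there are $g_j\in\frac12\mathcal B_j$ and unit vectors $\zeta_j\to\zeta$ in $T_0$ such that, for each $\varepsilon$ and all large $j$, these differentials vanish on $\zeta_j$.

Intersect $W$ and $W_{j,g_j}$ with an affine 2-plane through $z_*$ that contains the direction $v$ and is transverse to $W$. We obtain curves $\varphi_j\to\varphi$ with $\varphi(0)=z_*$ and $\varphi'(0)=v$. They are graphs over $\mathbb Cv$ of slope at most $\theta/2$, defined on a disc $|w|<3w_0$. Put
$$h_j(w)=-\partial_{\zeta_j}R_j(g_j,\varphi_j(w)),\qquad\ell_j(w)=\partial_zR_j(g_j,\varphi_j(w)).$$
Then $\ell_j\to\ell$ with $\ell(0)=\ell_*$. By Cauchy's estimates, $|h_j|\le C|t_j|^{-C_0}$. For each $\varepsilon$ and large $j$,
$$h_j(w)=\ell_j(w)\,\eta_{g_j,\zeta_j}(\varphi_j(w))\quad\text{whenever }\varphi_j(w)\text{ is }\varepsilon\text{-safe}.\tag{14}$$

**Claim.** For each $\varepsilon$ there are $\varepsilon'$ and $n_0$ such that the following holds for large $j$. Suppose that $|w|\le2w_0$, $n\ge n_0$, $|a|^n\le|t_j|^{-1/2}$, and $\delta(F^i\varphi_j(w))\ge\varepsilon$ for $i\le n$. Then $\varphi_j(w')$ is $\varepsilon'$-safe for some $w'$ with $|w'-w|\le|a|^{-n}$.

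To prove it, fix $p\ge1$ with $|a|^p\varepsilon\ge8$. By (8), there is $w_1$ within $|a|^{-n-p}$ of $w$ such that $\delta(F^{n+p}\varphi_j(w_1))\ge4\rho_0$. On the ball of radius $2\rho_0|a|^{-n-p}$ about $\varphi_j(w_1)$, we have
$$\delta\circ F^i\ge\min(\varepsilon/2,\,2\rho_0|a|^{-p})\quad\text{for }i\le n+p.$$
Hence $F_{g_j}^i-F^i=O(|t_j||a|^i)=o(1)$ there. The $(n+p)$-th rescaling of $\varphi_j$ has slope at most $\theta/2$ and second derivative $O(|a|^{-n})$. By Cauchy's estimates, the image under $F_{g_j}^{n+p}$ of the part of $\varphi_j$ in this ball contains a disc of $\mathcal D_\theta$, provided $n_0$ and $j$ are large. Proposition 6 now proves the Claim.

We next bound $h_j$. Let $w_0\le\rho_1<\rho_2\le2w_0$. By Lemma 4 and the maximum principle, there is $\varepsilon$, independent of $j$, such that $\max_{|w|\le\rho_1}|h_j|$ is at most the maximum of $|h_j|$ over
$$\{|w|\le(\rho_1+\rho_2)/2\}\cap\varphi_j^{-1}(K_\varepsilon).$$
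By the Claim, each point of this set is within $O(|t_j|^{1/2})$ of a point $w'$ with $\varphi_j(w')$ $\varepsilon'$-safe. There $|h_j|\le C$, by (14). Cauchy's estimates give
$$\max_{|w|\le\rho_1}|h_j|\le C+C|t_j|^{1/2}\max_{|w|\le\rho_2}|h_j|.$$
Applying this $\lceil2C_0\rceil$ times shows that $h_j$ is uniformly bounded on $|w|\le w_0$.

Let $h$ be a limit of the $h_j$ on $|w|<w_0$. If $\varphi(w)\in K_\varepsilon$, the Claim applies with $\varepsilon/2$ for each fixed $n\ge n_0$ and all large $j$. So there are $w_j\to w$ with $\varphi_j(w_j)$ $\varepsilon'$-safe. By (14), $h(w)=\ell(w)\eta(\varphi(w))$. Thus $(\varphi,\ell)$ is extendable on $|w|<w_0$, and Lemma 7 contradicts $\zeta\in T_0\setminus\{0\}$. ∎

The last step is a transversality argument in the tradition of [BE, AGMV, GTV]. We use the following known formula. Let $\mathcal M$ be an algebraic family of dimension $N$ in $\mathcal H$. Its fibred Green current $\widehat T$ on $\mathcal M\times\mathbb P^k$ has continuous local potentials, and pulling it back by the dynamics multiplies it by $d$. On the fibre over $g$, its $k$-th power is $\mu_g$.

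On $\mathcal M\times(\mathbb P^k)^N$, let $\Theta$ be the sum of the $N$ pullbacks of $\widehat T$, and let $\mathbf C$ be the $N$-fold fibre product of the critical set. Then
$$(\mathrm{pr}_{\mathcal M})_*\big(\Theta^{kN}\wedge[\mathbf C]\big)=c\,(dd^c\mathfrak L)^N,\qquad c>0.\tag{15}$$
This combines the formula $dd^c\mathfrak L=(\mathrm{pr}_{\mathcal M})_*(\widehat T^k\wedge[\operatorname{Crit}])$ of [BaB] with the product formula for hypersurfaces in [GTV, §1.2].

**Proposition 9.** *For large $j$, $\frac12\mathcal B_j\subset\mathrm{Bif}_{\max}$.*

*Proof.* Let $g\in\frac12\mathcal B_j$ and $\mathcal M=(g+T_0)\cap\mathcal H$. This slice is transverse to the conjugacy class of $g$, and $\mathfrak L$ is invariant under conjugacy. So it suffices to show that $g$ lies in the support of $(dd^c\mathfrak L|_{\mathcal M})^N$. Suppose it does not.

By Proposition 8, choose $\varepsilon$-safe points $z^1,\dots,z^N\in W_{j,g}$ whose differentials form a basis of $T_0^*$. Consider the germ at $(g,z^1,\dots,z^N)$ of the $kN$-dimensional manifold
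$$\mathbf W=\{(g',y^1,\dots,y^N):g'\in\mathcal M,\ y^i\in W_{j,g'}\}.$$
By (15), Proposition 3(i) and the invariance of $\Theta$, the measure $\Theta^{kN}$ vanishes on $\sigma(\mathbf W)$ and on all its forward images.

By the choice of the $z^i$, the map $(g',y)\mapsto(y^i-z^i(g'))_i$ is a local biholomorphism from $\mathbf W$ to $V^N$. Let $\Xi$ be the parameter component of its inverse, so that $\Xi(0)=g$.

Let $u=(u^i)$ with $|u^i|<\varepsilon/4$. Pull $z_n^i(g')+u^i$ back $n$ times by the inverse branches of $F_{g'}$ along the orbit of $z^i$, and subtract $z^i(g')$. This defines holomorphic maps $G_n(g',u)\in V^N$ with $G_n=O(2^{-n})$, for $g'$ in a fixed neighbourhood of $g$. For large $n$, the contraction principle solves
$$g'=\Xi(G_n(g',u))$$
by a holomorphic map $g'=g_n(u)$, and $g_n\to g$ uniformly. Thus
$$u\mapsto\Big(g_n(u),\ \big(\sigma(z_n^i(g_n(u))+u^i)\big)_i\Big)$$
parametrizes part of a forward image of $\sigma(\mathbf W)$.

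A subsequence of these maps converges to $u\mapsto(g,(\sigma(z^i_\infty+u^i))_i)$, with $\delta(z_\infty^i)\ge\varepsilon$. The Monge–Ampère operator is continuous under uniform convergence of potentials. So $\mu_g^{\otimes N}$ vanishes on $\prod_i\sigma B(z_\infty^i,\varepsilon/4)$.

On the other hand, $\mu_L$ is the image of Haar measure, and $g\mapsto\mu_g$ is continuous. By compactness, for large $j$ the measure $\mu_g$ charges $\sigma B(z,\varepsilon/4)$ for every $z\in V$. This is a contradiction. ∎

**Proof of the Theorem.** Let $\xi\notin\mathcal E$ and $E=\{t:f_t\notin\Omega\}$. If $E$ had positive upper density at $0$, Proposition 3 would give $t_j\in E$, and Proposition 9 would give $f_{t_j}\in\Omega$. So $E$ has density zero at $0$, which is the first assertion.

This holds on almost every complex line through $L$. Integrating in polar coordinates and applying dominated convergence shows that $L$ is a Lebesgue density point of $\Omega$. ∎
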